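\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}\newcommand{\EE}{\mathbb E}\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Bb}{\mathcal B}\newcommand{\Ee}{\mathcal E}\newcommand{\Ff}{\mathcal F}
\newcommand{\Ii}{\mathcal I}\newcommand{\Nn}{\mathcal N}\newcommand{\Pp}{\mathcal P}
\newcommand{\Ss}{\mathcal S}\newcommand{\Tt}{\mathcal T}\newcommand{\Vv}{\mathcal V}
\newcommand{\Ww}{\mathcal W}
\newcommand{\sm}{\mathsf m}\newcommand{\sn}{\mathsf n}\newcommand{\sG}{\mathsf G}
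\newcommand{\sK}{\mathsf K}\newcommand{\sL}{\mathsf L}\newcommand{\sR}{\mathsf R}
\newcommand{\sX}{\mathsf X}\newcommand{\sJ}{\mathsf J}\newcommand{\sE}{\mathsf E}
\newcommand{\HS}{{\rm HS}}\newcommand{\Sine}{{\rm Sine}_1}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\dist}{dist}

\title[GOE statistics on antitrees and cubes]{GOE statistics for Anderson models on antitrees of polylogarithmic width and on cubes in $\ZZ^3$ with deformed Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sadel showed that the Anderson model with fixed disorder on the antitree of width $s$ over an $n\times r$ grid has GOE statistics, for almost every energy in a certain set, along some sequences $s\gg n\gg r$. We prove convergence to the $\Sine$ process at every energy of that set with at most one exception, and along every sequence with $n\ge r$ and $\frac nr\log^Cn\le s\le \min\{r^2,(nr)^{2/3}\}/\log^Cn$. This covers the operators $\Pp\Delta+\Vv$ on cubes in $\ZZ^3$ and on square slabs of polylogarithmic height. The lower bound on $s$ is the predicted localization threshold up to the power of the logarithm. The proof works over grids of any dimension $d\geq2$. It also gives GOE statistics and delocalization for the usual Anderson model with Gaussian potential on cubes in $\ZZ^d$, at couplings as large as a negative power of the logarithm of the side length.
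\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Anderson model \cite{And} is the sum of the adjacency operator of a graph and an independent identically distributed (i.i.d.) potential. Where it is localized, its local eigenvalue statistics are Poissonian \cite{Mi}. If the eigenfunctions spread over the whole sample, one expects instead the $\Sine$ process, the bulk limit of the Gaussian Orthogonal Ensemble (GOE). We normalize this process to intensity one. The symbol $\Rightarrow$ stands for weak convergence of point processes, that is, convergence of $\EE\exp(-\sum_i\phi(x_i))$ for all $0\le\phi\in C_c^\infty(\RR)$.

For lattice boxes, GOE statistics were obtained by Valk\'o and Vir\'ag \cite{VV} and by Sadel and Vir\'ag \cite{SV}, on long strips with a vanishing potential. Sadel \cite{Sa} kept the disorder fixed and replaced each site of an $n\times r$ grid by a group of $s$ sites. The resulting graph is called an antitree. He found, for almost every energy, sequences $s_k\gg n_k\gg r_k\to\infty$ along which the limit is $\Sine$. These proofs use transfer matrices. The length is sent to infinity first, along a subsequence adapted to the energy, and the final sequence comes from a diagonal argument. They do not apply to a prescribed sequence of boxes, such as cubes.

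Much more is known for band matrices, whose off-diagonal entries are random as well \cite{XYYY,YY,DYYY,LY}. For diagonal disorder on $\ZZ^d$, quantum diffusion is known somewhat beyond the kinetic time \cite{ESaY,BDH}, and the preprint \cite{O1} establishes absolutely continuous spectrum on an interval for $d\ge3$. The preprint \cite{O2} proves GOE statistics for weak disorder on random regular graphs. To our knowledge, \cite{VV,SV,Sa} have remained the only results on GOE statistics for diagonal disorder on boxes or on antitrees over them.

In this paper we treat all boxes in an explicit range. As in \cite{Sa}, the antitree is reduced to a grid with a potential of variance of order $1/s$. We then build up this potential in continuous time and follow the resolvent along a characteristic, a method used for instance in \cite{SW,YY}. The three quantities which control the flow are those of \cite{O1}: the entrywise square of the resolvent, the $\ell^4$ norm of its rows (see also \cite{BDH}), and the inverse of the Laplacian given by the Ward identity. Our feedback equation \eqref{eq-feedback} is a continuous version of the self-consistent reset in \cite{O1}. The resulting local law includes $d=2$ and holds down to a polylogarithmic multiple of the level spacing.

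The step from there to eigenvalue statistics is a second flow. It shows that the empirical fourth moments of neighboring eigenvectors are Gaussian, as Berry's random wave picture predicts \cite{Be}; for Dyson Brownian motion compare \cite{BY}. The last piece of the diagonal noise then acts like a GOE matrix, and the theorem of Landon, Sosoe and Yau \cite{LSY} applies. Inserting a small GOE component goes back to \cite{ESY}. It was justified through eigenvector information in \cite{XYYY} and \cite{O2}.

\subsection{The graphs and the random matrices}

Let $d\ge2$ and $\BB=\prod_{j=1}^d\{1,\dots,L_j\}$ with $L_1\le\dots\le L_d$. Put $N=|\BB|$ and let $A$ be the adjacency matrix of $\BB\subset\ZZ^d$. Let $P_s$ be the $s\times s$ matrix with all entries equal to $1/s$.

\begin{definition}
The Anderson model on the antitree of width $s$ over $\BB$, with point weight $w\in\RR$ and single site distribution $\nu$, is
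$$H^w_{\BB,s}=(A+w)\otimes P_s+\Vv ,$$
where $\Vv$ is diagonal with independent $\nu$-distributed entries $v_{x,k}$, $x\in\BB$, $1\le k\le s$.
\end{definition}

For $d=2$, $L_1=r$, $L_2=n$ this is the matrix $H^w_{n,r,s}$ of \cite{Sa}. Let
$$e(k)=2\sum_{j=1}^d\cos k_j,\qquad \sm(E)=\int_{[-\pi,\pi]^d}\frac{(2\pi)^{-d}\,dk}{e(k)-E-i0},\qquad \rho(E)=\frac1\pi\im\sm(E).$$
We call $E\in(-2d,2d)$ \emph{regular} if $E\ne0$ and $E$ is not a critical value of $e$, i.e. $E\notin 2d+4\ZZ$.

\subsection{Main results}

\begin{assumption}
The distribution $\nu$ is fixed, is supported in $[-\sigma,\sigma]$ and is not a point mass.
\end{assumption}

For $|\lambda|>\sigma$ let $h_\lambda^{-1}$ and $\sigma_\lambda^2$ be the mean and the variance of $(\lambda-v)^{-1}$ under $\nu$. Put $Q=(\log N)^{C_0}$, where $C_0$ is a large constant depending only on $d$. A number $s$ is \emph{admissible} for $\BB$ if
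\begin{equation}\label{eq-adm}
Q\Big(1+\frac{L_d^2}{N}\Big)\ \le\ s\ \le\ Q^{-1}\min_{1\le j\le d}(L_1\cdots L_j)^{2/(2j-1)} .
\end{equation}

\begin{theo}\label{th-main}
Let $|\lambda|>\sigma$ be such that $E=h_\lambda-w$ is regular. Along every sequence of boxes with $N\to\infty$ and admissible widths $s$,
$$N\rho(E)\,(1+h_\lambda^2\sigma_\lambda^2)\,\spec\big(H^w_{\BB,s}-\lambda\big)\ \Rightarrow\ \Sine .$$
\end{theo}

For $d=2$ the energies considered in \cite{Sa} are $I_{w,\nu}=\{\lambda:|\lambda|>\sigma,\ |h_\lambda-w|<4\}$. The theorem covers all of them except the solution of $h_\lambda=w$, if there is one. At that energy $\rho$ is infinite. Condition \eqref{eq-adm} holds for large $n$ if
$$\frac nr\,(\log n)^{C_0+1}\ \le\ s\ \le\ (\log n)^{-C_0-1}\min\{r^2,(nr)^{2/3}\}.$$

Let $\Delta_{n,r,s}$ be the adjacency matrix of the $n\times r\times s$ box in $\ZZ^3$, periodic in the third direction, and let $\Pp$ average over that direction. As observed in \cite{Sa}, $\Pp\Delta_{n,r,s}=(A+2)\otimes P_s$. So the following is a special case.

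\begin{theo}\label{th-cube}
Let $\lambda\in I_{2,\nu}$, $h_\lambda\ne2$, and $(\log L)^{C_0+1}\le s\le L^{4/3}(\log L)^{-C_0-1}$. With $\rho$ the density for $d=2$,
$$L^2\rho(h_\lambda-2)(1+h_\lambda^2\sigma_\lambda^2)\,\spec\big(\Pp\Delta_{L,L,s}+\Vv-\lambda\big)\ \Rightarrow\ \Sine\qquad (L\to\infty).$$
In particular this holds for the cubes $s=L$.
\end{theo}

The proof also applies to the undeformed Laplacian.

\begin{theo}\label{th-anderson}
Let $V$ be diagonal with i.i.d. standard Gaussian entries, let $N\to\infty$, and let $g^{-2}$ be admissible for $\BB$. Then $N\rho(E)\spec(A+gV-E)\Rightarrow\Sine$ for every regular $E$. Moreover, with probability tending to one, all normalized eigenvectors $\varphi$ with eigenvalue in a given compact set of regular energies satisfy $\|\varphi\|_\infty^2\le(\log N)^{C}/N$.
\end{theo}

\begin{remark}
(i) Theorem \ref{th-main} contains explicit sequences with $s\gg n\gg r$, for example $r\sim n^{3/4}$, $s\sim n^{9/8}$. It does not contain the sequences of \cite{Sa} in which $r$ grows arbitrarily slowly.

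(ii) For $d=2$, scaling theory \cite{AALR} predicts localization unless $s\gtrsim n/r+\log r$. So the lower bound in \eqref{eq-adm} should be optimal up to the power of the logarithm. We do not prove this converse. Theorem \ref{th-anderson} shows that eigenvectors of the planar Anderson model are still delocalized on squares of side $\exp(g^{-c})$.

(iii) One expects GOE statistics at most energies up to $s\ll N$. Our upper bound comes from counting eigenvalues of $A$ in windows of length $1/s$, a lattice point problem (Lemma \ref{lem-torus}). For $d\ge3$ the results should also hold with $s$ large and fixed, or $g$ small and fixed. Neither extension is proved here.
\end{remark}

\noindent\textbf{Conventions.} We write $\ell=\log N$ and $\ip x=1+|x|$, and $N$ is large. Constants $c,C>0$ may depend on $d$, $\nu$, the energy window and the test function. In an exponent they depend on $d$ only, and in particular not on $C_0$. Three large exponents $C_1\ll C_2\ll C_0$ are fixed in this order. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le\ell^CY$ w.o.p. Vectors are identified with diagonal matrices, $e_x$ are the basis vectors, $\circ$ is the entrywise product, and $\|\cdot\|$ is the Euclidean or operator norm.

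\section{Effective energy and effective potential}\label{sec-eff}

Following \cite{Sa}, define
\begin{equation}\label{eq-eff}
v_x^\lambda=\Big(\frac1s\sum_{k=1}^s\frac1{\lambda-v_{x,k}}\Big)^{-1},\qquad X^{\rm eff}_x=h_\lambda-v^\lambda_x,\qquad E=h_\lambda-w .
\end{equation}

\begin{lemma}\label{lem-red}
Theorem \ref{th-main} follows from $N\rho(E)\spec(A+X^{\rm eff}-E)\Rightarrow\Sine$.
\end{lemma}

\begin{proof}
Let $|\lambda'|>\sigma$ and $u_x=\frac1s\sum_k\psi(x,k)$. The equation $H^w_{\BB,s}\psi=\lambda'\psi$ says that $\psi(x,k)=((A+w)u)_x/(\lambda'-v_{x,k})$. Averaging over $k$, we see that $\psi\mapsto u$ is a bijection from the eigenspace onto the kernel of $K(\lambda')=A+w-v^{\lambda'}$. Note that $K(\lambda)=A+X^{\rm eff}-E$.

Since $s\ge Q$, Hoeffding's inequality gives w.o.p., uniformly in $x$ and $|\lambda'-\lambda|\le N^{-1/2}$,
$$\partial_{\lambda'}v_x^{\lambda'}=(v_x^{\lambda'})^2\,\frac1s\sum_k(\lambda'-v_{x,k})^{-2}=\kappa+o(1),\qquad\kappa=1+h_\lambda^2\sigma_\lambda^2 .$$
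By the min-max principle, each ordered eigenvalue $\epsilon_j(\lambda')$ of $K(\lambda')$ decreases on this interval with slope $-\kappa+o(1)$. Hence the eigenvalues of $H^w_{\BB,s}$ within $O(1/N)$ of $\lambda$ are the points $\lambda+\epsilon_j(\lambda)/(\kappa+o(1))$, with multiplicity.
\end{proof}

From now on $g^{-2}$ is within a constant factor of an admissible number. In particular
\begin{equation}\label{eq-g}
cN^{-2/3}\le g^2\le C/Q,\qquad L_1\ge cQ .
\end{equation}

\begin{definition}
A potential is \emph{nearly Gaussian} if $X_x=g\Phi(Z_x)$, where the $Z_x$ are i.i.d. standard Gaussians and $\Phi=\Phi_N$ is Lipschitz with $|\Phi(0)|\le1$ and $|\Phi'-1|\le Q^{-1/5}$.
\end{definition}

Appendix \ref{app-A} shows that $X^{\rm eff}$ may be replaced by such a potential. Until then $X$ is nearly Gaussian. Its mean is $O(g)$. Our estimates are uniform for energies in a compact interval $\Ii$ of regular energies, so we absorb the mean into the energy and assume that it vanishes.

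Let $B_x$ be independent Brownian motions with filtration $\Ff_t$. Realize $Z_x=B_x(g^2)/g$ and put $X_x(t)=\EE[X_x|\Ff_t]$. It\^o's formula gives $dX_x=\varsigma_x\,dB_x$ with $\varsigma_x(t)=\EE[\Phi'(Z_x)|\Ff_t]$. Thus
\begin{equation}\label{eq-Ht}
H_t:=A+X(t),\qquad H_0=A,\qquad H_{g^2}=A+X,\qquad|\varsigma_x-1|\le Q^{-1/5}.
\end{equation}

\section{The free resolvent}\label{sec-free}

Let $H$ be real symmetric and $Z$ diagonal with $c\tau\le\im Z\le C\tau$. Then $G=(H-Z)^{-1}$ is complex symmetric, $\|G\|\le C/\tau$, and the Ward identity $\im G=\bar G(\im Z)G$ holds. In particular $\tau\|Ge_a\|^2\asymp\im G_{aa}$. We attach to $G$ the quantities
$$T_{ab}=|G_{ab}|^2,\qquad S_{ab}=G_{ab}^2,\qquad Y_a=\sum_b|G_{ab}|^4,\qquad Y=\max_aY_a .$$
Given positive weights $\mu$, let $\varrho_a=\tau(T\mu)_a/\mu_a$ and $\sL=\varrho-\tau T$. Then $\sL\mu=0$, and for real $v=\mu f$,
\begin{equation}\label{eq-L}
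\ip{v,\sL v}=\frac\tau2\sum_{a,b}\mu_a\mu_bT_{ab}(f_a-f_b)^2 .
\end{equation}
So $0\le\sL\le2\max\varrho$, and $\ip{v,\sL v}\asymp\tau\|[f,G]\|_\HS^2$ if $\mu\asymp1$. Inverses of $\sL$ are taken on $\mu^\perp$.

\begin{lemma}\label{lem-pert}
Let $G'=(H-Z')^{-1}$ be a second such resolvent. Suppose that $\|Ge_a\|^2\le C/\tau$ and $\|(Z-Z')Ge_a\|\le\delta\tau^{1/2}$ for all $a$, with $\delta\le1$. Then
$$\max_{a,b}|G_{ab}-G'_{ab}|+\tau\|T-T'\|+\tau\|S-S'\|\le C\delta .$$
\end{lemma}

\begin{proof}
From $G'-G=G'(Z'-Z)G$ we get $\|(G'-G)e_a\|\le C\delta\tau^{-1/2}$, and so $\|G'e_a\|^2\le C/\tau$. The Cauchy--Schwarz inequality now bounds the entries of $G'-G$ and the absolute row sums of the symmetric matrices $T-T'$ and $S-S'$.
\end{proof}

In the rest of this section $E\in\Ii$, $\sm=\sm(E)$, $\tau\asymp g^2$, $|E'-E|\le\tau$, and
$$z=E'+\tau\sm,\qquad M=(A-z)^{-1},\qquad M_k=(e(k)-z)^{-1},\qquad q_0=\tau^{1/8}.$$
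Let $\TT=\prod_j\ZZ/(2L_j+2)\ZZ$ and $N'=|\TT|\asymp N$. Sums over momenta run over the dual lattice of $\TT$ in $(-\pi,\pi]^d$. With $\theta$ running through the $2^d$ coordinate reflections, the method of images gives
\begin{equation}\label{eq-images}
M_{ab}=\sum_\theta\det\theta\;M^\TT(a-\theta b),\qquad M^\TT(x)=\frac1{N'}\sum_ke^{ikx}M_k .
\end{equation}
Let $\sG(z,x)=(2\pi)^{-d}\int e^{ikx}(e(k)-z)^{-1}dk$ and $\sG(x)=\sG(E+i0,x)$. We use the measures
$$\gamma_E=(2\pi)^{-d}\delta(e(k)-E)\,dk,\qquad \gamma^\TT=\frac\tau{N'}\sum_k|M_k|^2\delta_k .$$
Note that $\im\sG=\pi\hat\gamma_E$.

\begin{lemma}\label{lem-torus}
{\rm (a)} We have $|\sG(x)|\le C\ip x^{-1/3}$. If $|x_j|\le L_j+1$ for all $j$, then $|M^\TT(x)-\sG(x)|\le Q^{-c}$.

{\rm (b)} The total mass of $\gamma^\TT$ is of order one, and $\gamma^\TT\{|e-z|\ge K\tau\}\le C/K$ for fixed $K\geq1$. If $p(k)=\sum_ja_j\sin(k_j+b_j)$ with $|a|=1$, then $\gamma^\TT\{|p|\le\delta\}\le C\delta^c+Q^{-c}$.

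{\rm (c)} The sum $\frac\tau{N'}\sum_k|M_kM_{k+q}|$ is at most $C$ for all $q$, and at most $Q^{-c}$ for $|q|>q_0$.

{\rm (d)} For $|q|\le q_0$ we have $|\frac\tau{N'}\sum_kM_kM_{k+q}|\le Q^{-c}$.
\end{lemma}

\begin{proof}
(a) Write $c_j=\cos k_j$. On the vector $\sin k_j\,e_i-\sin k_i\,e_j$, which is tangent to $\{e=E\}$, the Hessian of $e$ equals $-2(c_i+c_j)(1-c_ic_j)$. Since $k$ is not critical, some $|c_i|<1$. If all these values vanished, then $c_i=-c_j$ for all $i\neq j$, which forces $E=0$. So the level surface has a nonzero principal curvature at every point. Stationary phase \cite[Ch.~VIII]{St} gives $|\hat\gamma_E(x)|\le C\ip x^{-1/2}$. Also $|\partial_E^j\hat\gamma_E(x)|\le C\ip x^j$.

Up to a rapidly decaying term, $\sG(z,x)$ is the Cauchy transform of $E\mapsto\hat\gamma_E(x)$ times a smooth cutoff. A compactly supported function with supremum $\alpha$ and Lipschitz constant $\beta$ has Cauchy transform $O(\alpha\log(2+\beta/\alpha))$. Hence, for $\im z>0$ and $z$ near $\Ii$,
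$$|\sG(z,x)|\le C\ip x^{-1/2}\log(2+|x|),\qquad|\partial_z\sG(z,x)|\le C\ip x^2 .$$
Together these give $|\sG(z,x)-\sG(x)|\le C\tau^c$. Shifting the contour gives $|\sG(z,x)|\le C\tau^{-1}e^{-c\tau|x|}$.

By Poisson summation, $M^\TT(x)=\sum_y\sG(z,x+y)$ with $y\in\prod_j(2L_j+2)\ZZ$. Here $|x+y|\ge|y|/2$, and at most $C\max_jR^j/(L_1\cdots L_j)$ of the $y\neq0$ have $|y|\le R$. Summing over dyadic $R\le\ell^2/\tau$ and using \eqref{eq-adm}, the terms $y\ne0$ contribute at most
$$\ell^C\max_j\frac{\tau^{-(j-1/2)}}{L_1\cdots L_j}+N^{-1}\le Q^{-c}.$$
The argument applies to all $z$ with $|z-E|\le C\tau$, $\im z\ge c\tau$. It is uniform over real trigonometric polynomials of degree one close to $e$.

(b) The total mass is $\im M^\TT(0)/\im\sm$. The tail bound follows from (a) at $z+iK\tau$.

We claim that $p$ does not vanish on an open piece of $\{e=E\}$. Otherwise pick $i\ne j$ and freeze the other coordinates so that $0<|c_i+c_j|<2$. Then $p$ vanishes on an arc of the connected analytic curve $c_i+c_j={\rm const}$, hence on the whole curve. The curve is invariant under $k_i\to-k_i$ and $k_j\to-k_j$. So $p$ contains neither $\sin k_i$ nor $\sin k_j$, and $c_i,c_j$ have equal coefficients. Thus $p$ is a nonzero multiple of $e$, contradicting $E\ne0$.

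Therefore $\prod_\theta p(\theta k)$, a polynomial of degree at most $2^d$ in $(c_j)$, does not vanish identically on the convex set $\{c\in[-1,1]^d:2\sum c_j=E\}$. By compactness its supremum there is bounded below. By the Remez inequality \cite{BG}, the set where it is $O(\delta)$ has Lebesgue measure $O(\delta^{2^{-d}})$. In the variables $c_j$ the measure $\gamma_E$ has density $C\prod|\sin k_j|^{-1}$. Moreover $\gamma_E\{|\sin k_j|\le\kappa\}\le C\kappa^{1/2}$, by the decay of $\hat\gamma_E$ and a Fej\'er kernel. Optimizing $\kappa$ gives $\gamma_E\{|p|\le\delta\}\le C\delta^c$.

Finally, expand a smooth cutoff $\chi(p/\delta)$ in a Fourier series. By (a) and \eqref{eq-g}, $|M^\TT(x)-\sG(x)|\le CQ^{-c}\ip x$ on all of $\ZZ^d$. So $\gamma^\TT\{|p|\le\delta\}\le C\delta^c+C\delta^{-C}Q^{-c}$. Monotonicity in $\delta$ completes the proof.

(c) The first bound is Cauchy--Schwarz. The function
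$$b_q(k)=e(k+q)-e(k)=-4\sum_j\sin(q_j/2)\sin(k_j+q_j/2)$$
is a function $p$ as in (b) times a factor of order $|q|$. Where $|b_q|\ge\tau^{1/4}$, use $M_kM_{k+q}=(M_k-M_{k+q})/b_q$ and $\frac1{N'}\sum|M_k|\le C\tau^{-1/2}$. On the complement use Cauchy--Schwarz and (b).

(d) With $e_\alpha=e+\alpha b_q$ we have $M_kM_{k+q}=\int_0^1\partial_z(e_\alpha(k)-z)^{-1}d\alpha$. Apply the proof of (a) to $e_\alpha$ at $x=0$. The term $y=0$ has bounded $z$-derivative. The other terms have total derivative $O(Q^{-c}/\tau)$ by Cauchy's estimate.
\end{proof}

The next proposition provides the initial data for the flow. The damping has to depend on the site because $M_{xx}$ is not close to $\sm$ near the boundary.

\begin{proposition}\label{prop-init}
Let $m_x=M_{xx}$, $\mu=\im m$ and $G=(A-E'-\tau m)^{-1}$. There is $\omega=Q^{-c}\ge 3Q^{-1/5}$ such that:
\begin{enumerate}
\item[(a)] $\mu_x\ge c$, $|m_x|\le C$, $|G_{ab}|\le C$ and $\|m-\sm\|_4^4\le\omega N$;
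\item[(b)] $|G_{xx}-m_x|+\tau Y+\tau\|S\|\le\omega$;
\item[(c)] $\sL$ is invertible on $\mu^\perp$, and $\ip{v,\sL^{-1}v}\le C\|v\|^2+\omega\tau\|v\|_1^2$ for $v\perp\mu$;
\item[(d)] $\tau\sum_{a,b}|G_{ab}|^4(f_a-f_b)^2\le\omega\ip{\mu f,\sL\mu f}$ for all real $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: entries.} By \eqref{eq-images} and Lemma \ref{lem-torus}(a),
\begin{equation}\label{eq-decay}
|M_{ab}|\le C\ip{a-b}^{-1/3}+Q^{-c},\qquad|m_a-\sm|\le C\dist(a,\ZZ^d\setminus\BB)^{-1/3}+Q^{-c}.
\end{equation}
To bound $\mu_a$ we may assume $a_j\le(L_j+1)/2$ by symmetry. Then
$$\mu_a=\pi\int\prod_j(1-\cos2a_jk_j)\,d\gamma_E+O(Q^{-c}).$$
Any sequence $(a,E)$ has a subsequence on which $E$ converges and each $a_j$ is constant or tends to infinity. By the decay of $\hat\gamma_E$, the factors with $a_j\to\infty$ become $1$ in the limit. The limit is positive, so $\mu_a\ge c$.

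For a coordinate hyperplane $\{y_j=y_j^0\}\subset\TT$, Lemma \ref{lem-torus}(c) gives
$$\tau\sum_{y:\,y_j=y_j^0}|M^\TT(y)|^2\le\frac1{2L_j+2}\sum_{q\parallel e_j}\frac\tau{N'}\sum_k|M_kM_{k+q}|\le C(q_0+L_j^{-1})+Q^{-c}.$$
Split $\BB$ into a boundary layer of thickness $Q^{c'}$, with $c'$ small, and its complement. With \eqref{eq-decay} we obtain $\|m-\sm\|_4^4\le Q^{-c}N$ and $\tau\|(m-\sm)Me_a\|^2\le Q^{-c}$. So Lemma \ref{lem-pert} compares $M$ and $G$ with $\delta=Q^{-c}$. In particular $G$ satisfies the first bound in \eqref{eq-decay}. Splitting $Y_a$ at $|a-b|=Q^{c'}$ and using the Ward identity gives $\tau Y\le Q^{-c}$.

\emph{Step 2: the matrix $S$.} Extend a real function $f$ on $\BB$ to $\prod\{0,\dots,L_j+1\}$ by its nearest value, and then evenly to $\TT$. Put $\hat f(q)=\frac1{N'}\sum_xf_xe^{-iqx}$. In the sine eigenbasis of $A$, indexed by $k\in(0,\pi)^d$, multiplication by an even function $h$ has the entries
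$$h_{kk'}=\sum_\theta\det\theta\;\hat h(k-\theta k').$$
Hence for every set $\mathcal K$ of momenta,
\begin{equation}\label{eq-hkk}
\sum_{k\in\mathcal K,\,k'}h_{kk'}^2|M_kM_{k'}|\le C\sum_q\hat h(q)^2\sum_{k\in\mathcal K}|M_kM_{k-q}| .
\end{equation}
Write $f=f^1+f^2$, where $f^1$ contains the frequencies $|q|\le q_0$. Call $k$ \emph{interior} if $|\sin k_j|>2q_0$ for all $j$. The other momenta have $\gamma^\TT$-measure at most $Q^{-c}$. For interior $k$ we have $f^1_{kk'}=\widehat{f^1}(k-k')$.

Consider $\tau\ip{f,(M\circ M)f}=\tau\sum f_{kk'}^2M_kM_{k'}$. By \eqref{eq-hkk}, Lemma \ref{lem-torus}(c) and Cauchy--Schwarz, the terms containing $f^2$ or a non-interior $k$ are $O(Q^{-c}\|f\|^2)$. By reflection symmetry, the rest equals $2^{-d}\tau\sum_{|q|\le q_0}\hat f(q)^2\sum_kM_kM_{k-q}$ up to the same error, where $k$ now runs over all momenta. So Lemma \ref{lem-torus}(d) gives $\tau\|M\circ M\|\le Q^{-c}$. By Lemma \ref{lem-pert}, (a) and (b) are proved.

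\emph{Step 3: the Dirichlet form.} Define the seminorms
$$\Nn(f)^2=\tau\|[f,M]\|_\HS^2=\tau\sum_{k,k'}f_{kk'}^2|M_k-M_{k'}|^2,\qquad\|f\|_*^2=N'\sum_q\hat f(q)^2\min\Big\{1,\frac{|q|^2}{\tau^2}\Big\}.$$
We show that $\Nn(f)\ge c\|f\|_*$.

Let $0<|q|\le q_0$. By Lemma \ref{lem-torus}(b), the interior $k\in(0,\pi)^d$ with $|e(k)-z|\le K\tau$ and $|b_{-q}(k)|\ge|q|/K$ have $\gamma^\TT$-measure at least $c$, if $K$ is a large constant. For them $|M_k-M_{k-q}|\ge c|M_k|\min\{1,|q|/\tau\}$. Thus $\Nn(f^1)\ge c\|f^1\|_*$. Next, by $\mu\ge c$, \eqref{eq-hkk} and Lemma \ref{lem-torus}(c),
$$\Nn(f^2)^2=2\tau\sum_a(f^2_a)^2\|Me_a\|^2-2\tau\Tr(f^2Mf^2\bar M)\ge c\|f^2\|^2_{\ell^2(\BB)}-Q^{-c}\|f^2\|^2_{\ell^2(\TT)} .$$

Split $\Nn^2=\Nn_{\rm near}^2+\Nn_{\rm far}^2$ according to whether $|k-k'|\le q_0$. Then $\Nn_{\rm far}(f^1)=0$. Only terms with $\theta\ne1$ contribute to $\Nn_{\rm near}(f^2)$. If $\theta$ reflects the coordinate $j$ and $q=k-\theta k'$ is fixed, then $|k-k'|\le q_0$ forces $|\sin(k_j-q_j/2)|\le q_0$, and likewise for $k'$. So Lemma \ref{lem-torus}(b) gives $\Nn_{\rm near}(f^2)\le Q^{-c}\|f^2\|_{\ell^2(\TT)}$. By the triangle inequality,
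$$2\Nn(f)\ge\Nn_{\rm near}(f)+\Nn_{\rm far}(f)\ge c\|f^1\|_*+c\|f^2\|_{\ell^2(\BB)}-Q^{-c}\|f^2\|_{\ell^2(\TT)}.$$
By our choice of extension,
$$\|f^2\|_{\ell^2(\TT)}\le C\|f^2\|_{\ell^2(\BB)}+C\|\nabla f^1\|_{\ell^2(\TT)}\le C\|f^2\|_{\ell^2(\BB)}+C\|f^1\|_* .$$
This proves $\Nn(f)\ge c\|f\|_*$.

Put $D=\tau(\sm-m)$. Since $[f,G]=G[A,f]G$, we have $[f,M]=(1+MD)[f,G](1+DM)$. Therefore
\begin{equation}\label{eq-coercive}
\ip{\mu f,\sL\mu f}\ge c\|f\|_*^2 .
\end{equation}

\emph{Step 4: proof of {\rm(c)} and {\rm(d)}.} At most $C\prod_j(1+L_j/R)$ momenta $q\ne0$ satisfy $|q|\le1/R$, and none do if $R>L_d$. A dyadic sum gives $\frac1{N'}\sum_{q\ne0}|q|^{-2}\le C\ell(1+L_d^2/N)\le C\ell/(Q\tau)$.

Let $v\perp\mu$. The constant part of $f$ does not contribute to $\ip{v,\mu f}$. The part with $|q|>\tau$ has $\ell^2$ norm at most $\|f\|_*$. By Cauchy--Schwarz, the part with $0<|q|\le\tau$ has squared supremum at most $C\ell Q^{-1}\tau\|f\|_*^2$. Hence $\ip{v,\mu f}^2\le C(\|v\|^2+\ell Q^{-1}\tau\|v\|_1^2)\|f\|_*^2$. Now (c) follows from \eqref{eq-coercive} by duality.

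In (d), pairs with $|a-b|>Q^{c'}$ satisfy $|G_{ab}|^4\le Q^{-c}T_{ab}$. The other pairs contribute at most $C\tau Q^{(d+2)c'}\|f\|_*^2$, and \eqref{eq-coercive} applies again.
\end{proof}

\section{The resolvent flow and the local law}\label{sec-flow}

Fix $t_*\in[g^2/2,g^2]$ and $\tau_*$ with $c\ell^{C_1}\le N\tau_*\le\omega^{-1/3}$. For $0\le t\le t_*$ put $\tau=\tau_t=\tau_*+t_*-t$. Let $m(0)$ be the vector $m$ of Proposition \ref{prop-init} for the parameter $\tau_0$. Define $m(t)$ and $G=G(t)$ by the pathwise differential equation
\begin{equation}\label{eq-feedback}
G=(H_t-E'-\tau m)^{-1},\qquad\tau\dot m=\ell\,\xi,\qquad\xi_x:=G_{xx}-m_x .
\end{equation}
The weights $\mu=\im m(0)$ in the definition of $\sL=\sL_t$ stay fixed. By It\^o's formula,
\begin{equation}\label{eq-dG}
dG=-\sum_xGe_xe_x^\top G\,\varsigma_x\,dB_x+GDG\,dt,\qquad D_x=(1+\ell)\xi_x+(\varsigma_x^2-1)G_{xx}.
\end{equation}
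Put
$$\Lambda=\max_{a,b}|G_{ab}(t)-G_{ab}(0)|+\|m(t)-m(0)\|_\infty,\qquad\Psi=\Big(\frac\ell{N\tau_*}\Big)^{1/2},$$
and on $\mu^\perp$,
$$\sR_t=\sL_t^{-1},\qquad\sK_t=\frac{\tau_t}{\tau_0}\sR_0+1-\frac{\tau_t}{\tau_0}.$$

\begin{proposition}\label{prop-flow}
W.o.p., for all $t\le t_*$,
\begin{equation}\label{eq-boot}
\Lambda\le\ell^6\Psi,\qquad\tau\|S\|\le\Psi^{1/3},\qquad\pm(\sR-\sK)\le\Psi^{1/3}\sK,\qquad\tau Y\le\Psi^2 .
\end{equation}
\end{proposition}

\begin{proof}
Note that $\omega\le\Psi^4$, and that $\Psi$ is smaller than any needed power of $1/\ell$ if $C_1$ is large. The inequalities \eqref{eq-boot} are strict at $t=0$. Stop all processes when one of them ceases to be strict. Up to that time $\im m\geq c$ and $\sL$ is invertible on $\mu^\perp$, so everything is well defined. By continuity it suffices to improve each bound by a factor $2$, w.o.p., up to the stopping time.

Before that time, $\|D\|\le C\ell^7\Psi$. The Ward identity gives $\varrho_a=1+O(\ell^6\Psi)$, hence $\sL\le3$, and $\|Ge_a\|^2\le C/\tau$. Consequently, for every vector $u$,
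\begin{equation}\label{eq-24}
\|Gu\|_4^2\le\|Gu\|\,\|Gu\|_\infty\le C\tau^{-3/2}\|u\|^2,\qquad\sum_aT_{xa}|(Gu)_a|^2\le Y^{1/2}\|Gu\|_4^2\le C\Psi\tau^{-2}\|u\|^2 .
\end{equation}
Martingales are estimated by Lemma \ref{lem-mart}. We apply it up to each of the $O(\ell)$ times $t_j$ with $\tau_{t_j}=2^j\tau_*$, so that the bounds scale with the current value of $\tau$.

\emph{Step 1: the entries.} The martingale part of $G_{ab}$ has quadratic variation at most $C\int Y\,dt\le C\ell\Psi^2$. So it is $O(\ell^{3/2}\Psi)$ w.o.p. Let $\mathcal M$ be the vector of the diagonal martingale parts. By \eqref{eq-feedback} and \eqref{eq-dG},
$$\tau\frac d{dt}(\xi-\mathcal M)=\big((1+\ell)\tau S-\ell\big)\xi+O(\omega),$$
with the error in the supremum norm. The matrix $\mu^{-1}\tau S\mu$ has norm at most $\max\varrho$ on $\ell^\infty$ and at most $e^{-2}$ on $\ell^2$. Put $p=\ell$. By the Riesz--Thorin theorem, its norm on $\ell^p$ is at most $1-2/\ell$. Thus $(1+\ell)\tau S$ has norm at most $\ell$ with respect to $|y|_p:=\|y/\mu\|_p$, and the term $-\ell$ compensates it:
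$$\tau\frac{d}{dt}|\xi-\mathcal M|_p\le2\ell|\mathcal M|_p+C\omega .$$
Since $N^{1/p}=e$, the norm $|\cdot|_p$ is comparable to the supremum norm. Integration gives $\|\xi\|_\infty\le C\ell^{7/2}\Psi$, and so $\|D\|\le C\ell^{9/2}\Psi$. As $|(GDG)_{ab}|\le C\|D\|/\tau$, one more integration gives $\Lambda\le C\ell^{11/2}\Psi$.

\emph{Step 2: the matrix $S$.} With $\Gamma_x=\diag(Ge_x)$,
\begin{equation}\label{eq-dS}
dS=-2\sum_x\Gamma_xG\Gamma_x\,\varsigma_x\,dB_x+\big(S\varsigma^2S+2G\circ(GDG)\big)dt .
\end{equation}
By \eqref{eq-24},
$$\sum_x\|\Gamma_xG\Gamma_xu\|^2\le C\Psi\tau^{-2}\sum_x\|\Gamma_xu\|^2\le C\Psi\tau^{-3}\|u\|^2 .$$
The same holds for the adjoints, which are the complex conjugates. So the martingale part of $S$ is $\prec\Psi^{1/2}/\tau$. Bounding row sums gives $\|G\circ(GDG)\|\le C\|D\|\tau^{-2}$, and $\|S\varsigma^2S\|\le C\Psi^{2/3}\tau^{-2}$. Hence $\tau\|S\|\prec\Psi^{1/2}$.

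\emph{Step 3: the matrix $\sR$.} The drift of $T_{ab}$ is $\sum_x\varsigma_x^2T_{ax}T_{xb}+2\re\bar G_{ab}(GDG)_{ab}$. We insert it into \eqref{eq-L}, with $v=\mu f$. For the first term we use the identity
$$\frac\tau2\sum_{a,b,x}\mu_a\mu_bT_{ax}T_{xb}(f_a-f_b)^2=\sum_{a,x}\varrho_x\mu_x\mu_aT_{ax}(f_a-f_x)^2-\frac1\tau\|\sL v\|^2 .$$
The summands on the left are nonnegative, so the factors $\varsigma_x^2$ cause a relative error $O(\omega)$. For the second term note that $[f,GDG]=[f,G]DG+GD[f,G]$. By Cauchy--Schwarz it contributes at most $C\|D\|\,\|[f,G]\|_\HS^2$. Since $\dot\tau=-1$, we arrive at
\begin{equation}\label{eq-dL}
d\sL=\frac1\tau(\sL-\sL^2+\sE)\,dt+\sum_x\sX_x\,dB_x,\qquad\pm\sE\le C\ell^7\Psi\,\sL .
\end{equation}
All these matrices are symmetric and annihilate $\mu$. Put $y^x_a=(f_a-f_x)G_{ax}$. Writing $f_a-f_b=(f_a-f_x)-(f_b-f_x)$, we find
$$(\sX_xv)_a=-2\varsigma_x\re\big[y^x_a\,\tau(\bar G\mu G)_{ax}-\tau G_{ax}(\bar G\mu y^x)_a\big],\qquad\sum_x\|y^x\|^2\le\frac C\tau\ip{v,\sL v}.$$
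We claim that
\begin{equation}\label{eq-noise}
\sum_x\sX_x\sR\sX_x\le\frac{C\Psi}\tau\,\sL .
\end{equation}
By $\sR\le2\sK$ and Proposition \ref{prop-init}(c), $\ip{u,\sR u}\le C\|u\|^2+2\omega\tau\|u\|_1^2$ for $u\perp\mu$. We take $u=\sX_xv$. Cauchy--Schwarz gives $\|\sX_xv\|_1^2\le C\|y^x\|^2/\tau$, which settles the $\ell^1$ part. By \eqref{eq-24}, the second term of $\sX_xv$ has squared $\ell^2$ norm at most $C\Psi\|y^x\|^2$.

For the first term, the Ward identity gives $\tau|(\bar G\mu G)_{ax}|\le|G_{ax}(0)|+C\Lambda$. Distinguishing whether $|G_{ax}(0)|\le\Lambda$, we bound its squared norm, summed over $x$, by
$$C\Lambda^2\sum_x\|y^x\|^2+C\sum_{a,x}|G_{ax}(0)|^4(f_a-f_x)^2\le\frac{C(\Lambda^2+\omega)}\tau\ip{v,\sL v}.$$
Here we used Proposition \ref{prop-init}(d) and $\sL_0\le C\sL$. The latter follows from $\sR\le2\sK\le6\sR_0$. This proves \eqref{eq-noise}.

It\^o's formula turns \eqref{eq-dL} into
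$$d\Big(\frac{\sR-\sK}\tau\Big)=\Big(-\frac{\sR\sE\sR}{\tau^2}+\frac1\tau\sum_x\sR\sX_x\sR\sX_x\sR\Big)dt-\frac1\tau\sum_x\sR\sX_x\sR\,dB_x .$$
The deterministic matrix $\sK_t/\tau_t=\sR_0/\tau_0+1/\tau_t-1/\tau_0$ increases with $t$. So the integrated drift lies between $\pm C\ell^8\Psi\,\sK_t/\tau_t$. For the martingale up to time $t_j$ put $\sJ=(\sK_{t_j}/\tau_{t_j})^{-1/2}$. Then $\sR/\tau\le2\sJ^{-2}$, hence $\sR\sJ^2\sR\le2\tau\sR$, and \eqref{eq-noise} gives
$$\sum_x\big(\tau^{-1}\sJ\sR\sX_x\sR\sJ\big)^2\le C\Psi\tau^{-2}\,\sJ\sR\sJ\le C\Psi/\tau .$$
So the martingale, conjugated by $\sJ$, is $\prec\Psi^{1/2}$. Since $\sK\ge1/3$, we have $\sJ^{-2}\le C\sK_t/\tau_t$ when $\tau_t\le2\tau_{t_j}$. Therefore $\pm(\sR-\sK)\le\ell^C\Psi^{1/2}\sK$ w.o.p.

\emph{Step 4: the fourth moments.} Let $v=Te_a$, so that $\|v\|^2=Y_a$ and $\|v\|_1\le C/\tau$. By \eqref{eq-dS}, the drift of $Y_a=\sum_b|S_{ab}|^2$ is at most
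$$C\ip{v,Tv}+C\|S\|Y_a+CY_a^{3/4}\|GDGe_a\|_4 .$$
By \eqref{eq-24} the last term is at most $C\Psi^{3/2}\|D\|\tau^{-2}$.

Let $v'$ be the projection of $v$ onto $\mu^\perp$. Then $\|v-v'\|^2\le C\|v\|_1^2/N$ and $\|v'\|_1\le C\|v\|_1$. On $\mu^\perp$ we have
$$\sL\ge\sK^{-1}-3\Psi^{1/3}\ge2-\sK-3\Psi^{1/3}\ge1-\frac\tau{\tau_0}\sR_0-3\Psi^{1/3}.$$
Since $\tau T=\varrho-\sL$, Proposition \ref{prop-init}(c) yields the Nash-type inequality
$$\tau\ip{v,Tv}\le C\Big(\Psi^{1/3}+\frac\tau{\tau_0}\Big)Y_a+\frac C\tau\Big(\frac1{N\tau}+\omega\Big).$$

The martingale part of $Y_a$ is $-4\re\sum_x\int G_{ax}(Gu)_x\varsigma_x\,dB_x$ with $u_b=\bar S_{ab}G_{ab}$. Here $\|u\|^2=\sum_b|G_{ab}|^6\le C\Lambda^2Y+CY(0)\le\ell^C\Psi^4/\tau$. By \eqref{eq-24} this martingale is $\prec\Psi^{5/2}/\tau$. Finally $\int(\Psi^{1/3}+\tau/\tau_0)\tau^{-1}dt\le C$. Gronwall's inequality gives, w.o.p.,
$$\tau Y\le C\Big(\frac1{N\tau_*}+\omega\Big)+\ell^C\Psi^{5/2}\le\frac12\Psi^2 .\qedhere$$
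\end{proof}

\begin{theo}[Local law]\label{th-local}
There is $c_1=c_1(d)\in(0,1/5)$ with the following property. Let $t\in[g^2/2,g^2]$ and $G(z)=(H_t-z)^{-1}$. W.o.p., simultaneously for all $z=E+i\eta$ with $E\in\Ii$ and $\ell^{C_1}\le N\eta\le Q^{c_1}$,
\begin{align}
&c\le\im G_{xx}(z)\le C\quad\text{for all }x,\label{eq-LL1}\\
&\frac1N\sum_x|G_{xx}(z)-\sm(E)|^2\le\frac{\ell^C}{N\eta},\label{eq-LL2}\\
&\Tr\big(f\im G\,f\im G\big)\le\ell^C(N\eta)^{-1/6}\,\eta^{-1}\|f\|^2\quad\text{for all real $f$ with }\textstyle\sum_xf_x=0.\label{eq-LL3}
\end{align}
The bound \eqref{eq-LL1} extends to $\ell^{C_1}/N\le\eta\le10$.
\end{theo}

\begin{proof}
By Lipschitz continuity and a union bound it suffices to treat one $z$. Write $z=E'+\tau_*\sm(E)$ and run the flow with $t_*=t$. We mark its final values by a tilde. Proposition \ref{prop-init}(c) and \eqref{eq-g} give $\|\sK_{t_*}-1\|\le C\tau_*/\tau_0+\omega N\tau_*\le\Psi$. So by \eqref{eq-boot}, $\tau_*\tilde T$ is within $C\Psi^{1/3}$ of the orthogonal projection onto $\mu$. By H\"older's inequality,
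$$\|(\tilde m-\sm)\tilde Ge_a\|\le C\tilde\Lambda\tau_*^{-1/2}+\|m(0)-\sm\|_4\,\tilde Y^{1/4}\prec\Psi\tau_*^{-1/2}.$$
So Lemma \ref{lem-pert} compares $\tilde G$ and $G(z)$ with $\delta\prec\Psi$. The three bounds now follow from $\|m(0)-\sm\|^2\le\omega^{1/2}N$ and $\im G\circ\im G=\frac12(T-\re S)$.

For larger $\eta$, write $\im G_{xx}$ as the Poisson integral of its values at height $\ell^{C_1}/N$. These values have total integral $\pi$, and they are of order one on an interval slightly larger than $\Ii$.
\end{proof}

W.o.p. $\|H_t\|\le2d+1$. Then the matrix $R(z):=|H_t-z|^{-1}$ satisfies
\begin{equation}\label{eq-R}
R(E+i\eta)\le C\sum_{k\ge0:\ 2^k\eta\le2}\im G(E+i2^k\eta),\qquad\text{so}\quad R_{xx}\le C\ell\quad\text{for }\ell^{C_1}/N\le\eta\le1 .
\end{equation}

\section{Fourth moments of eigenvectors}\label{sec-four}

Let $\Tt\in(\RR^N)^{\otimes4}$ be the symmetric tensor
$$\Tt(a,b,a',b')=\sum_xa_xb_xa'_xb'_x-\frac1N\big(\ip{a,b}\ip{a',b'}+\ip{a,a'}\ip{b,b'}+\ip{a,b'}\ip{a',b}\big).$$
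On eigenvectors, $N\Tt$ measures the deviation of the empirical fourth moments from Wick's rule. We fix the scales
$$U=\ell^{C_2},\qquad u=\frac UN,\qquad\eta_1=\frac{U^8}N,\qquad\eta_2=\frac{U^{11}}N,\qquad\eta_3=\frac{U^{41}}N,\qquad\eta_4=\frac{U^{450}}N,$$
and take $C_0$ so large that $U^{4000}\le Q^{c_1}$. Put $t_1=g^2-u$ and $H'=H_{t_1}$. From now on $E$ stays in a compact subset of the interior of $\Ii$. Energies within $Q/N$ of $E$ have the same value of $\sm$ up to $O(Q/N)$, which is negligible in \eqref{eq-LL2}.

\begin{proposition}\label{prop-wick}
There is a deterministic $E^\circ$ with $|E^\circ-E|\le\eta_4$ such that
$$N^2\eta_2^4\;\EE\big\langle\Tt,\big(|H'-E^\circ-i\eta_2|^{-1}\big)^{\otimes4}\,\Tt\big\rangle\le U^{-63}.$$
\end{proposition}

\begin{proof}
Let $t_0=t_1-(N\eta_4)^4/N$. For $t\in[t_0,t_1]$ and the $O(\ell)$ integers $k\ge0$ with $2^k\eta_4\le2$, put
$$z_k=E+i2^k\eta_4+(t_1-t)\sm,\qquad G_k=(H_t-z_k)^{-1},\qquad F=\sum_k\im G_k,\qquad\Ww_t=\ip{\Tt,F^{\otimes4}\Tt}.$$
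Write $y_k=\im z_k$, $\eta=y_0$, $\Theta=N\eta$ and $R=|G_0|$. These matrices commute and $|G_k|\le R$. As in \eqref{eq-R}, $cR\le F\le C\ell R$ w.o.p. Call $k$ \emph{small} if $y_k\le\Theta\eta$. All of Theorem \ref{th-local} applies near $z_k$ for small $k$.

We first show that for $\sum_xf_x=0$,
\begin{equation}\label{eq-que}
\|R^{1/2}fR^{1/2}\|_\HS^2\prec\Theta^{-1/6}\eta^{-1}\|f\|^2 .
\end{equation}
We may take $f$ real and have to bound $\Tr(f\im G_k\,f\im G_l)$ for $k\le l$. If $l$ is small, use $\im G_k\le(y_l/y_k)\im G_l$ and \eqref{eq-LL3}. Otherwise \eqref{eq-LL1} gives the bound $C\|f\|^2/y_l$.

By It\^o's formula $dF=\dot F\,dt+\sum_xF^x\varsigma_x\,dB_x$, where
$$\dot F=\sum_k\im(G_kD_kG_k),\qquad(D_k)_x=\varsigma_x^2(G_k)_{xx}-\sm,\qquad F^x=-\sum_k\im(G_ke_xe_x^\top G_k).$$
So the drift of $\Ww$ is
\begin{equation}\label{eq-dW}
4\ip{\Tt,(\dot F\otimes F^{\otimes3})\Tt}+6\sum_x\varsigma_x^2\ip{\Tt,(F^x\otimes F^x\otimes F\otimes F)\Tt}.
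\end{equation}

\emph{The first term.} For small $k$ we have $\|D_k\|_\HS^2\prec N/\Theta$ by \eqref{eq-LL2}. Split $D_k$ into its mean and a part to which \eqref{eq-que} applies. This gives $\||G_k|^{1/2}D_k|G_k|^{1/2}\|\prec\Theta^{-1/12}/\eta$. For the other $k$ the same bound follows from $\|D_k\|\prec1$. Hence $\pm\dot F\le\ell^C\Theta^{-1/12}F/\eta$ w.o.p., and the first term is $\prec\Theta^{-1/12}\Ww/\eta$.

\emph{The second term.} Let $\varphi_\alpha$ be a real orthonormal eigenbasis of $H_t$, with $F\varphi_\alpha=F_\alpha\varphi_\alpha$. Let $\Tt^{\alpha\beta}$ be the matrix $\Tt(\cdot,\cdot,\varphi_\alpha,\varphi_\beta)$. The second term is bounded by $O(\ell^2)$ expressions
$$\sum_{\alpha,\beta}F_\alpha F_\beta\sum_x\big|(G'\Tt^{\alpha\beta}G'')_{xx}\big|^2,\qquad G',G''\in\{G_k,\bar G_k\}_k .$$
Split the vector $((G'\Tt^{\alpha\beta}G'')_{xx})_x$ into its mean and its part of sum zero. We have
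$$|\Tr(fG'\Tt^{\alpha\beta}G'')|\le\|R^{1/2}fR^{1/2}\|_\HS\,\|R^{1/2}\Tt^{\alpha\beta}R^{1/2}\|_\HS .$$
By duality and \eqref{eq-que}, the part of sum zero contributes $\prec\Theta^{-1/6}\Ww/\eta$.

For the mean, let $q$ be the diagonal of $G'G''$ minus its average. By the definition of $\Tt$, we have $\Tr(G'\Tt^{\alpha\beta}G'')=\ip{\varphi_\alpha,(q-\frac2NG'G'')\varphi_\beta}$. So the mean contributes
\begin{equation}\label{eq-mean}
\frac1N\Big\|F^{1/2}\Big(q-\frac2NG'G''\Big)F^{1/2}\Big\|_\HS^2\prec\frac{\Theta^{-1/6}}{N\eta}\|q\|^2+\frac{\Tr R^6}{N^3}.
\end{equation}
Here $\|q\|^2\prec N/(\Theta\eta^2)$. Indeed, if one of the two indices is not small, then $|(G'G'')_{xx}|\le C\Theta^{-1/2}/\eta$ by the Ward identity. If both are small, $G'G''$ is a difference quotient or a derivative of the resolvent. Then \eqref{eq-LL2} gives the bound, directly for opposite half planes and through Cauchy's estimate for equal ones. Also $\Tr R^6\le CN\eta^{-5}$. Thus \eqref{eq-mean} is $\prec\Theta^{-7/6}\eta^{-3}$.

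\emph{Integration.} All quantities are deterministically bounded by a power of $N$, so exceptional events are negligible. We have shown
$$\frac d{dt}\EE\Ww\le\ell^C\big(\Theta^{-1/12}\eta^{-1}\,\EE\Ww+\Theta^{-7/6}\eta^{-3}\big),\qquad\dot\eta=-\im\sm .$$
At time $t_0$, by \eqref{eq-R} and $\Tr R^2\le CN/\eta$,
$$\Ww\prec\sum_{x,y}R_{xy}^4+N^{-2}(\Tr R^2)^2\prec N/\eta\le CN^2(N\eta_4)^{-4}.$$
Gronwall's inequality gives $\EE\Ww_{t_1}\le\ell^CN^2(N\eta_4)^{-3-1/6}$.

It remains to pass to the scale $\eta_2$. For $|E^\circ-E|\le\eta_4$ and real $\lambda$, the ratio $|\lambda-E-i\eta_4|/|\lambda-E^\circ-i\eta_2|$ is at most $C\eta_4/\eta_2$. Its average over $E^\circ$ is at most $C\ell$. Expand in the eigenbasis, and use the first bound for three tensor factors and the second for the fourth. The average over $E^\circ$ of the quantity in the proposition is then at most
$$\ell^CN^2\eta_2^4\,(\eta_4/\eta_2)^3\,N^2(N\eta_4)^{-19/6}=\ell^CU^{11-75}\le U^{-63}.\qedhere$$
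\end{proof}

\section{The GOE limit}\label{sec-goe}

\begin{proposition}\label{prop-goe}
Let $X$ be nearly Gaussian and let $E=E_N$ converge to a regular energy. Then $N\rho(E)\spec(A+X-E)\Rightarrow\Sine$.
\end{proposition}

\begin{proof}
\emph{Step 1: moving the energy.} Let $y=E^\circ-E$, with $E^\circ$ from Proposition \ref{prop-wick}. Then
$$X_x-E=g\Phi(Z_x+y/g)-E^\circ+O(Q^{-1/5}\eta_4).$$
The error moves the eigenvalues by $o(1/N)$. The laws of $(Z_x+y/g)_x$ and $(Z_x)_x$ differ by at most $\sqrt N|y|/g=o(1)$ in total variation, by \eqref{eq-g}. So we may assume $E=E^\circ$.

Let $G'$ and $R'$ be the resolvent of $H'$ and its absolute value. By Markov's inequality, the event
$$\Omega=\big\{N^2\eta_2^4\ip{\Tt,R'(E+i\eta_2)^{\otimes4}\Tt}\le U^{-60}\big\}\in\Ff_{t_1}$$
has probability $1-o(1)$. We work on $\Omega$.

\emph{Step 2: interpolation.} Let $\Pi$ be the spectral projection of $H'$ onto $[E-\eta_3,E+\eta_3]$. Let $b=\frac1N\sum(\lambda-E)^{-1}$, summed over the eigenvalues of $H'$ outside this interval. By \eqref{eq-LL1} and \eqref{eq-R}, w.o.p. $|b|\le C\ell$ and
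\begin{equation}\label{eq-window}
\frac1N\Tr\Pi G'(z)=\frac1N\Tr G'(z)-b+O\Big(\frac{|z-E|}{\eta_3}\Big)\qquad\text{for }|z-E|\le\eta_3/2 .
\end{equation}
Let $W$ be an $N\times N$ GOE matrix with off-diagonal variance $1/N$, and let $\zeta$ be a standard Gaussian. Take them independent of each other and of the potential. For $0\le a\le u$ put
$$H^a=H_{g^2-a}+\sqrt a\,\big(\Pi W\Pi+N^{-1/2}\zeta\big)-ab .$$
Then $H^0=A+X$. Denote the resolvent and the eigenpairs of $H^a$ by $G$ and $(\lambda_\alpha,\varphi_\alpha)$.

Let $z=E+i\eta$ with $u\le\eta\le1$. Given $\Ff_{t_1}$, the matrix $R'^{1/2}(H^a-H'+ab)R'^{1/2}$ is the final value of a matrix martingale. By \eqref{eq-R} its variance parameter is at most $C\ell u/\eta$. So Lemma \ref{lem-mart} gives $\|R'^{1/2}(H^a-H')R'^{1/2}\|\prec(u/\eta)^{1/2}$. Since $R'^{1/2}(H'-z)R'^{1/2}$ is unitary, a Neumann series shows that for $\eta\ge\ell^Cu$,
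\begin{equation}\label{eq-stab}
G(z)=G'(z)+R'^{1/2}K R'^{1/2},\qquad\|K\|\prec(u/\eta)^{1/2},\qquad\text{and w.o.p.}\quad\im G(z)\le2R'(z).
\end{equation}

Fix $0\le\phi\in C_c^\infty(\RR)$ and put $f(\lambda)=\phi(N(\lambda-E))$. Let $I$ be the set of $\alpha$ with $\lambda_\alpha\in{\rm supp}\,f$, and $J$ the set of $\alpha$ with $|\lambda_\alpha-E|\le\eta_2$. From \eqref{eq-stab} and \eqref{eq-R},
$$|I|\prec U,\qquad|J|\prec U^{11},\qquad\|\varphi_\alpha\|_\infty^2\prec U/N\quad(\alpha\in I).$$
Moreover the projection onto the $\varphi_\alpha$, $\alpha\in J$, is at most $4\eta_2R'(E+i\eta_2)$. Write $\Pi_{\alpha\beta}=\ip{\varphi_\alpha,\Pi\varphi_\beta}$. By the definition of $\Omega$ and $\|(1-\Pi)R'\|\le1/\eta_3$, we get
\begin{equation}\label{eq-near}
N\sum_x\varphi_\alpha(x)^2\varphi_\beta(x)^2=1+2\delta_{\alpha\beta}+O(U^{-30}),\qquad\Pi_{\alpha\beta}=\delta_{\alpha\beta}+O(U^{-30})\qquad(\alpha,\beta\in J).
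\end{equation}

\emph{Step 3: comparison of the generators.} Let $\Upsilon(H)=e^{-\Tr f(H)}$ and $f'_\alpha=f'(\lambda_\alpha)$. Let $f'_{\alpha\beta}=(f'_\alpha-f'_\beta)/(\lambda_\alpha-\lambda_\beta)$, read as $f''(\lambda_\alpha)$ for equal eigenvalues. The second derivative of $\Upsilon$ in a direction $K$ is
$$\Upsilon\sum_{\alpha,\beta}\big(f'_\alpha f'_\beta K_{\alpha\alpha}K_{\beta\beta}-f'_{\alpha\beta}K_{\alpha\beta}^2\big).$$
It\^o's formula and Gaussian integration by parts give $\frac d{da}\EE[1_\Omega\Upsilon(H^a)]=-\frac12\EE[1_\Omega\Upsilon(H^a)\Ee]$, where
\begin{align*}
\Ee&=\sum_{\alpha,\beta}\big(C^1_{\alpha\beta}f'_\alpha f'_\beta-C^2_{\alpha\beta}f'_{\alpha\beta}\big)-2b\sum_\alpha f'_\alpha,\\
C^1_{\alpha\beta}&=\sum_x\varsigma_x^2\varphi_\alpha(x)^2\varphi_\beta(x)^2-\tfrac1N\big(1+2\Pi_{\alpha\beta}^2\big),\\
C^2_{\alpha\beta}&=\sum_x\varsigma_x^2\varphi_\alpha(x)^2\varphi_\beta(x)^2-\tfrac1N\big(\delta_{\alpha\beta}+\Pi_{\alpha\alpha}\Pi_{\beta\beta}+\Pi_{\alpha\beta}^2\big).
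\end{align*}
By \eqref{eq-near}, both coefficients are $O(U^{-30}/N)$ on $J\times J$. So these pairs contribute $\prec NU^{-8}$. What remains of $\Ee$ is
\begin{equation}\label{eq-far}
2\sum_{\alpha\in I}f'_\alpha\Big(\sum_{\beta\notin J}\frac{C^2_{\alpha\beta}}{\lambda_\beta-\lambda_\alpha}-b\Big).
\end{equation}
Replace $\lambda_\alpha$ in the denominator by $z_1=E+i\eta_1$. For $\beta\notin J$ this changes $(\lambda_\beta-\lambda_\alpha)^{-1}$ by at most $C(\eta_1/\eta_2)\im(\lambda_\beta-E-i\eta_2)^{-1}$. Since $\im G_{xx}(E+i\eta_2)\prec1$, the inner sum changes by $\prec U^{-3}$. By \eqref{eq-near}, adding the terms $\beta\in J$ costs less. The complete sum is
$$\sum_\beta\frac{C^2_{\alpha\beta}}{\lambda_\beta-z_1}=\sum_x\varsigma_x^2\varphi_\alpha(x)^2G_{xx}(z_1)-\frac{\Pi_{\alpha\alpha}}N\Tr\Pi G(z_1)+O(U^{-8}).$$
By \eqref{eq-LL2} and \eqref{eq-stab}, $\sum_x|G_{xx}(z_1)-\sm|^2\prec NU^{-7}$. With $\|\varphi_\alpha\|_\infty^2\prec U/N$, the first term differs from $\sm$ by $\prec U^{-3}$. By \eqref{eq-LL2} and \eqref{eq-window}--\eqref{eq-near}, $\frac1N\Pi_{\alpha\alpha}\Tr\Pi G(z_1)$ differs from $\sm-b$ by $\prec U^{-3}$. So the bracket in \eqref{eq-far} is $\prec U^{-3}$, and $\Ee\prec NU^{-2}$. Deterministically $|\Ee|\le N^C$. Integrating over $a$ gives
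\begin{equation}\label{eq-compare}
|\EE\Upsilon(A+X)-\EE\Upsilon(H^u)|\le\ell^C/U+o(1)\to0 .
\end{equation}

\emph{Step 4: Dyson Brownian motion.} We have $H^u=H'+\sqrt u\,\Pi W\Pi+y'$, where $y'=\sqrt{u/N}\zeta-ub=O(\ell u)$ w.o.p. This matrix commutes with $\Pi$, and only its block on the range of $\Pi$ contributes to $\Upsilon$. By \eqref{eq-LL1} and \eqref{eq-window}, the rank $\sn$ of $\Pi$ is of order $U^{41}$. On that range,
$$H^u-E=\frac\sn N\big(V+\sqrt t\,W_\sn\big),\qquad V=\frac N\sn(H'-E+y'),\qquad t=\frac U\sn ,$$
where $W_\sn$ is a normalized $\sn\times\sn$ GOE matrix, conditionally on $H'$ and $\zeta$. The Stieltjes transform of $V$ is $m_V(z)=\frac1N\Tr\Pi G'(E-y'+\sn z/N)$.

By \eqref{eq-LL1} and \eqref{eq-window}, $\im m_V\asymp1$ for $|\re z|\le\sn^{-1/4}$ and $\sqrt U/\sn\le\im z\le c$. This persists up to $\im z=10$ because $\|V\|\le C$. So Theorem \ref{th-lsy} applies with $\delta=1/100$.

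To identify the density, let $\epsilon>0$ be small. By \eqref{eq-LL2} and \eqref{eq-window}, the map $\kappa\mapsto m_V(i\epsilon+t\kappa)$ sends the closed disc of radius $U^{-1/4}$ around $\sm-b$ into itself. It has a fixed point there. As $b$ is real, $\rho_{V,t}=\rho(E)+o(1)$. Hence $N\rho(E)\spec(H^u-E)\Rightarrow\Sine$, and \eqref{eq-compare} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th-main}, \ref{th-cube} and \ref{th-anderson}]
The first claim of Theorem \ref{th-anderson} is Proposition \ref{prop-goe} with $\Phi(z)=z$. For an eigenpair $(\lambda,\varphi)$ we have $\varphi(x)^2\le\eta\im G_{xx}(\lambda+i\eta)$, so the second claim follows from \eqref{eq-LL1}.

For Theorem \ref{th-main} put $g=h_\lambda^2\sigma_\lambda/\sqrt s$. Propositions \ref{prop-goe} and \ref{prop-swap} give $N\rho(E)\spec(A+X^{\rm eff}-E)\Rightarrow\Sine$, and Lemma \ref{lem-red} applies. Theorem \ref{th-cube} is the case $d=2$, $w=2$, $L_1=L_2=L$.
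\end{proof}

\appendix

\section{Harmonic means and nearly Gaussian potentials}\label{app-A}

Let $g=h_\lambda^2\sigma_\lambda/\sqrt s$. By \eqref{eq-eff},
$$X^{\rm eff}_x=gF(V_x),\qquad F(y)=\frac y{1+gy/h_\lambda},\qquad V_x=\frac1{\sigma_\lambda\sqrt s}\sum_{k=1}^s\Big(\frac1{\lambda-v_{x,k}}-\frac1{h_\lambda}\Big).$$
The variable $V=V_x$ is uniformly sub-Gaussian, but it may be discrete.

\begin{lemma}\label{lem-match}
There is $V'=\Phi_0(Z)$, with $Z$ standard Gaussian and $|\Phi_0(0)|+|\Phi_0'-1|\le Cs^{-1/4}$, with the following property. Suppose $|\Upsilon|\le1$ on $\RR$, and $\Upsilon|_{[-\ell^2,\ell^2]}$ extends analytically to the disc $|y|\le e^4\ell^2$ with bound $e$. Then $|\EE\Upsilon(V)-\EE\Upsilon(V')|\le CN^{-3}$.
\end{lemma}

\begin{proof}
We use a truncated Gram--Charlier series. Let $\mathrm{He}_k(y)=\EE(y+iZ)^k$ be the Hermite polynomials, so that $|\mathrm{He}_k(y)|\le(|y|+\sqrt k)^k$. Write $\EE e^{zV-z^2/2}=\sum_kc_kz^k$, where $c_k=\EE\,\mathrm{He}_k(V)/k!$. For complex $|z|\le s^{1/12}$ this function equals $\exp O(|z|^3/\sqrt s)=1+O(s^{-1/4})$. Hence $|c_k|\le Cs^{-1/4-k/12}$ for $k\ge1$.

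Put $p=\sum_{1\le k\le\ell}c_k\mathrm{He}_k$ and let $\gamma$ be the Gaussian density. The signed density $(1+p)\gamma$ has the same moments as $V$ up to order $\ell$. Moreover $|p|\le Cs^{-1/4}$ on $[-\ell^2,\ell^2]$. Let $V'$ have density proportional to $(1+p1_{[-\ell^2,\ell^2]})\gamma$. By the Gaussian and sub-Gaussian tails, the moments of $V$ and $V'$ up to order $\ell$, restricted to $[-\ell^2,\ell^2]$, differ by at most $e^{-c\ell^4}$. On that interval $\Upsilon$ differs from its Taylor polynomial of degree $\lfloor\ell\rfloor$ by $O(e^{-4\ell})$. This gives the estimate.

Let $\Phi_0$ be the increasing map taking $Z$ to $V'$. The density of $V'$ is $(1+O(s^{-1/4}))\gamma$. Comparing tails gives $|\Phi_0(z)-z|\le Cs^{-1/4}/\ip z$. Therefore $\Phi_0'=(1+O(s^{-1/4}))\,\gamma(z)/\gamma(\Phi_0(z))=1+O(s^{-1/4})$.
\end{proof}

Modify $F$ outside $[-\ell^2,\ell^2]$ so that it is continuous with slope one there. W.o.p. this does not change $X^{\rm eff}$. The potential $X_x=gF(V'_x)$ is then nearly Gaussian.

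\begin{proposition}\label{prop-swap}
For $0\le\phi\in C_c^\infty(\RR)$, the expectations of $\exp(-\Tr\phi(N(H-E)))$ for $H=A+X^{\rm eff}$ and $H=A+X$ differ by $o(1)$.
\end{proposition}

\begin{proof}
Let $z_0=E+i/N$, $\Bb=\ell^{C_1+2}$ and $p=\lceil\ell\rceil$. For the resolvent $G$ of $H$ put
$$\Xi=\sum_{a,b}\Big(\frac{G_{ab}(z_0)G_{ab}(\bar z_0)}{\Bb^2}\Big)^p,\qquad\Ss=\int\phi(y)\,\frac{\Tr G(z_y)-\Tr G(\bar z_y)}{2\pi iN}\,dy,\qquad z_y=E+\frac{y+i\Bb^{-2}}N,$$
and $\Upsilon=e^{-\Xi-\Ss}\in[0,1]$. We exchange $V_x$ for $V_x'$ one site at a time, by Lindeberg's method. Fix the other sites. Let $G^0$ be the resolvent with potential $0$ at $x$, and $\Gamma=\max_{a,b}|G^0_{ab}(z_0)|$. With potential $\xi$ at $x$,
\begin{equation}\label{eq-rank}
G=G^0-\frac\xi{1+\xi G^0_{xx}}\,G^0e_xe_x^\top G^0 .
\end{equation}

Suppose first that $\Gamma\le4\Bb$, and let $\xi$ be complex with $|\xi|\le\Bb^{-6}$. The Ward identity gives $\|G^0(z_0)e_x\|^2\le4N\Bb$. For $y\in{\rm supp}\,\phi$, the resolvent identity then gives $\|G^0(z_y)e_x\|^2\le CN\Bb^5$ and $|G^0_{xx}(z_y)|\le C\Bb^3$. So $\Ss$ is analytic in $\xi$ and $|\Ss-\Ss^0|\le1$. The entries of $G(z_0)$ and $G(\bar z_0)$ change by at most $8\Bb^{-5}\Gamma$. By Minkowski's inequality and $N^{1/p}\le e$,
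$$|\Xi-\Xi^0|\le\big((1+8e\Bb^{-5})^{2p}-1\big)\,\Xi^0\le\Xi^0 .$$
Thus $\Upsilon$ is analytic in $\xi$ and bounded by $e$. Since $Cg\ell^2\le\Bb^{-6}$, Lemma \ref{lem-match} bounds the cost of the exchange by $CN^{-3}$.

Suppose next that $\Gamma>4\Bb$. Then $\max|G_{ab}(z_0)|>2\Bb$ for all real $|\xi|\le\Bb^{-6}$, by \eqref{eq-rank} with the roles of $G$ and $G^0$ reversed. So $\Upsilon\le e^{-N}$ for these $\xi$, and the cost is again $O(N^{-3})$.

Hence the two expectations of $\Upsilon$ differ by $O(N^{-2})$. For $A+X$, \eqref{eq-R} gives $|G_{ab}(z_0)|\le C\ell^{C_1+1}\le\Bb/10$ w.o.p., so $\Xi\to0$ in probability. The choice $\phi=0$ transfers this to $A+X^{\rm eff}$.

Finally, $\Ss$ is the linear statistic of the Poisson integral of $\phi$ at height $\Bb^{-2}$. That integral differs from $\phi(y)$ by at most $C\Bb^{-2}/(1+y^2)$. On $\{\Xi\le1\}$ we therefore have
$$|\Ss-\Tr\phi(N(H-E))|\le C\Bb^{-2}N^{-1}\im\Tr G(z_0)\le C/\Bb .\qedhere$$
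\end{proof}

\section{Matrix martingales and Dyson Brownian motion}\label{app-B}

The first tool is a standard form of the noncommutative Khintchine inequality.

\begin{lemma}\label{lem-mart}
Let $Z_t=\sum_j\int_0^tK_j\,dB_j$ with adapted square matrices $K_j$ of size at most $N$. Suppose that $\|\sum_jK_jK_j^*\|$ and $\|\sum_jK_j^*K_j\|$ are bounded by a deterministic function $v(t)$. Then w.o.p. $\sup_{t\le t'}\|Z_t\|\le\ell\,(\int_0^{t'}v\,dt)^{1/2}$.
\end{lemma}

\begin{proof}
By Hermitian dilation we may assume $K_j=K_j^*$, of size at most $2N$. In an eigenbasis of $Z$ one sees that $\Tr(KZ^iKZ^{2p-2-i})\le\Tr(K^2Z^{2p-2})$. So It\^o's formula gives $\frac d{dt}\EE\Tr Z^{2p}\le p(2p-1)v\,\EE\Tr Z^{2p-2}$. By induction $\EE\Tr Z_{t'}^{2p}\le2N(2p\int v)^p$. Apply Doob's inequality with $p=\lceil\ell^{3/2}\rceil$.
\end{proof}

Let $V$ be a real symmetric $n\times n$ matrix and $m_V(z)=\frac1n\Tr(V-z)^{-1}$. For $\im z>0$ the equation $\kappa=m_V(z+t\kappa)$ has a unique solution $\kappa(z)$ in the upper half plane. Put $\rho_{V,t}=\frac1\pi\im\kappa(i0)$. Let $W_n$ be a GOE matrix with off-diagonal variance $1/n$.

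\begin{theo}[{\cite[Theorem 2.2]{LSY}}]\label{th-lsy}
Fix $\delta,c,C>0$. Let $V=V_n$ be deterministic with $\|V\|\le C$. Suppose that $c\le\im m_V(z)\le C$ for $|\re z|\le x_0$ and $y_0\le\im z\le10$, where $n^{\delta-1}\le y_0\le n^{-\delta}$ and $x_0\le n^{-\delta}$. Let $n^\delta y_0\le t\le n^{-\delta}x_0^2$. Then all correlation functions of $n\rho_{V,t}\spec(V+\sqrt t\,W_n)$ converge vaguely to those of $\Sine$.
\end{theo}

The $\Sine$ process is determined by its correlation functions, so the point processes converge weakly. Since the theorem applies to every such sequence $V_n$, the convergence is uniform over all $V$ satisfying the hypotheses. This justifies its conditional use in Section \ref{sec-goe}.

\end{document}
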